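\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\ve}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Intersection exponents of the fBm]{Intersection exponents of the fractional Brownian motion at and below the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a two-sided fractional Brownian motion in $\R^d$, $d\ge3$, with Hurst parameter $H$. It has double points exactly when $\ve=2-Hd$ is positive. We prove that, for small $\ve>0$, the sets $B([-T,-1])$ and $B([1,T])$ are disjoint with probability $T^{-\zeta+o(1)}$, where
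\[
\zeta=\kappa_d\,\ve+O\big(\ve^{3/2}\log(1/\ve)\big),\qquad \kappa_d=\frac{2\,\Gamma(d/2)}{d\,\Gamma(d/4)^2}.
\]
When $Hd=2$, the probability that the two halves of the path stay more than one unit apart has the exact order $(\log T)^{-\kappa_d}$. Both results extend, with explicit constants, to every pattern of avoidance among finitely many independent paths. We deduce that the cut times have Hausdorff dimension $1-\kappa_d\ve+o(\ve)$, and that the lower tail exponent of the intersection local time of the two halves tends to $\kappa_d$.
\end{abstract}
\maketitle

\section{Introduction}
Let $B=\{B_t\}_{t\in\R}$ be a two-sided fractional Brownian motion in $\R^d$ with Hurst parameter $H$ and $B_0=0$. Denote by $p_h$ the heat kernel at time $h$. The self-intersections of $B$ in an interval $J$ are measured by the behavior, as $h\to0$, of
\[
I^h(J):=\int_{\{s,t\in J,\ s<t\}}p_h(B_t-B_s)\,ds\,dt .
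\]
After the work of Rosen \cite{Ro} in the plane, Hu and Nualart \cite{HN} showed that $I^h-\E[I^h]$ converges in $L^2$ when $Hd<\frac32$. Jaramillo and Nualart \cite{JN} obtained functional limit theorems for $Hd>\frac32$. The fluctuations in these theorems come from pairs of nearby times, and nothing happens to them at $Hd=2$. Yet this is the critical value for the geometry of the path: double points exist if and only if $Hd<2$ (see \cite{Ta}). They are detected by
\begin{equation}\label{eq:alpha}
I^h([-1,1])-I^h([-1,0])-I^h([0,1])=\int_{[0,1]^2}p_h(B_s-B_{-t})\,ds\,dt,
\end{equation}
which for $Hd<2$ converges, without renormalization, to the intersection local time $\alpha$ of the past and the future. In this paper we ask how likely the past and the future are to avoid each other.

For Brownian motion this question leads to the intersection exponents. They give the dimension of the cut times \cite{La96} and the lower tails of intersection local times \cite{KM}. In the plane they were computed by Lawler, Schramm and Werner \cite{LSW}. In the critical dimension four, Lawler \cite{La91,La92} proved that two random walks of length $T$ avoid each other with probability of order $(\log T)^{-1/2}$. Duplantier \cite{Du} derived expansions of the exponents in powers of $4-d$, by a formal renormalization in non-integer dimension.

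For the fractional Brownian motion, the distance $2-Hd$ to the critical dimension is a real parameter, so such an expansion has a precise meaning. Long-range interactions play the same role in Slade's work on spin models \cite{Sl}. However, the Markov property, on which the Brownian theory rests, is lost. For $H\neq\frac12$ there are results on one-dimensional persistence \cite{Mo,Mon}, on slow points \cite{KL}, and on the intersection local times of independent paths \cite{WX,BX}. We know of no earlier evaluation of a nonzero intersection exponent with $H\ne\frac12$ and $d\geq2$.

Our main results are Theorems \ref{thm:sub}--\ref{thm:tail}. Fix finitely many independent copies $B^1,B^2,\dots$ of $B$. Each has two \emph{arms}, $\{B^i_t\}_{t\ge0}$ and $\{B^i_{-t}\}_{t\ge0}$. Let $\Pc$ be a nonempty set of unordered pairs of distinct arms, and define the event
\[
A(S,T):=\big\{|Y_s-Y'_t|>\eta\ \text{ for all }\{Y,Y'\}\in\Pc\text{ and }s,t\in[S,T]\big\},
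\]
where $\eta=0$ if $Hd<2$ and $\eta=1$ if $Hd=2$. Suppose that $n_1$ pairs in $\Pc$ consist of the two arms of one path, and that there are $n_2$ other pairs. Put
\begin{equation}\label{eq:theta}
\theta:=\kappa_d\,n_1+\frac{n_2}{2},\qquad \kappa_d:=\frac{2\,\Gamma(d/2)}{d\,\Gamma(d/4)^2}.
\end{equation}

\begin{theorem}\label{thm:sub}
Let $d\ge3$, $\frac32\le Hd<2$ and $\ve=2-Hd$. The limit
\[
\zeta_\Pc:=-\lim_{T\to\infty}\frac{\log\Pb(A(1,T))}{\log T}
\]
exists in $[0,\infty]$. As $H\uparrow\frac2d$, it satisfies $\zeta_\Pc=\theta\ve+O\big(\ve^{3/2}\log(1/\ve)\big)$.
\end{theorem}

\begin{theorem}\label{thm:crit}
Let $d\ge3$ and $Hd=2$. There are constants $C$ and $S_0$ such that, for all $T\ge S\ge S_0$,
\[
C^{-1}\Big(\frac{\log S}{\log T}\Big)^{\theta}\le\Pb(A(S,T))\le C\Big(\frac{\log S}{\log T}\Big)^{\theta}.
\]
\end{theorem}

For $k$ mutually avoiding independent arms, $\theta=k(k-1)/4$. With the formal substitution $\ve=2-d/2$, Theorem \ref{thm:sub} then gives the first term of Duplantier's expansion. The constant $\kappa_d$ records the dependence between the two arms of one path. For instance,
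\[
\kappa_3=0.393\ldots,\qquad \kappa_4=\tfrac12,\qquad \kappa_6=\tfrac{8}{3\pi},\qquad\kappa_8=\tfrac32 .
\]
The case $d=4$ of Theorem \ref{thm:crit} concerns Brownian motion and corresponds to Lawler's estimates.

The two theorems have a common proof. Let $v$ be the expected volume of the set $B^1([0,1])-B^2([0,1])$. When $Hd<2$, scaling shows that the images of the $n^2$ unit squares of $[0,n]^2$ lose exactly the fraction $1-n^{-\ve}$ of their expected volume by overlapping. We compute the same fraction from the overlaps of pairs of squares, and find an explicit multiple of $v\log n$. This determines $v$ to first order, and with it the probability of an intersection in a block of $\ve^{-1/2}$ logarithmic time scales. Many blocks are then combined by a Gaussian H\"older inequality for the upper bound, and by a local lemma for the lower bound.

The first step is a quantitative form of L\'evy's proof that the planar Brownian curve has zero area \cite{Le}. The idea of deriving a renormalization equation for Brownian intersection probabilities by subdividing time is due to Aizenman \cite{Ai}, and we order the squares as in Lawler's first-intersection decomposition \cite{La91}. The induction in the lower bound is that of the one-sided Lov\'asz local lemma (see \cite{PS}).

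We call $t$ a \emph{local cut time} if $B([t-r,t))\cap B((t,t+r])=\emptyset$ for some $r>0$.

\begin{theorem}\label{thm:dim}
Let $d\ge3$, and let $\ve=2-Hd>0$ be small. Almost surely, the local cut times in every nonempty open interval form a set of the same deterministic Hausdorff dimension, equal to
\[
1-\kappa_d\,\ve+O\big(\ve^{3/2}\log(1/\ve)\big).
\]
\end{theorem}

In particular, cut times and double points coexist, for a range of $H$, in every dimension $d\geq3$. The last result concerns the limit $\alpha$ of \eqref{eq:alpha}.

\begin{theorem}\label{thm:tail}
Let $d\ge3$, and let $\ve=2-Hd>0$ be small. There are $\omega=O\big(\ve^{1/2}\log(1/\ve)\big)$ and constants $c_H,C_H>0$ such that
\[
c_H\,x^{\kappa_d+\omega}\le\Pb(\alpha\le x)\le C_H\,x^{\kappa_d-\omega},\qquad 0<x\le1 .
\]
\end{theorem}

\noindent\textbf{Remark.} The plane is excluded because its critical Hurst parameter is $H=1$. Below the critical dimension we obtain the first term of the expansion, and not the exact value of $\zeta_\Pc$ for a given $H$.

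\medskip
Section 2 collects the Gaussian tools. In Section 3 we find the probability of an intersection in one block of scales. Section 4 contains the proofs of the four theorems, and Section 5 those of two technical lemmas.

\section{Preliminaries}
From now on $d\geq 3$ and $\frac32\le Hd\le2$. We put $\beta:=\frac1{2d}$, so that $H\ge3\beta$ and $1-H\ge2\beta$. The positive constants $c,C$, and those implied by $O(\cdot)$ and $\asymp$, depend only on $d$ and on the family of arms. The constants $c_H,C_H$ may also depend on $H$.

\subsection{Cameron--Martin norms}
Let $b$ be a real fractional Brownian motion. For a real function $g$ on $S\subset\R$, let $\|g\|_S$ be the supremum of $|\int g\,d\mu|$ over the finitely supported signed measures $\mu$ on $S$ with total mass zero and $\E[(\int b\,d\mu)^2]\le1$. This is the Cameron--Martin norm of the increments of $b$ on $S$. We use three standard facts.
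\begin{enumerate}
\item[(a)] Shifting a Gaussian process changes its law, in total variation, by at most the Cameron--Martin norm of the shift.
\item[(b)] If $\int g\,d\mu_i=0$ for all $i$, then the conditional variance of $\int b\,d\mu$ given all the $\int b\,d\mu_i$ is at least $(\int g\,d\mu)^2/\|g\|_\R^2$.
\item[(c)] We have $\|g(\cdot/r)\|_{rS}=r^{-H}\|g\|_S$. By the spectral representation of $b$, $\|g\|_\R^2\le C\int|\hat g(\xi)|^2|\xi|^{1+2H}d\xi\le C\|g\|^2_{W^{2,2}}$.
\end{enumerate}
Thus a smooth bump of height one and width $r$ has norm at most $Cr^{-H}$. Moreover, for $r\le\frac12$,
\begin{equation}\label{eq:cm}
\|g\|_{[-r,r]}\le Cr^{1-H}\sup_{[-1,1]}(|g'|+|g''|),\qquad \big\||\cdot|^{2H}\big\|_{[-r,r]}\le Cr^H .
\end{equation}
For the first bound, apply (c) to $g(r\,\cdot)-g(0)$ multiplied by a cutoff. The second follows by scaling from $|t|^{2H}=2\E[b_tb_1]-1+|1-t|^{2H}$.

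We also record that, for $0<x\le1$,
\begin{equation}\label{eq:trans}
\Pb\Big(\inf_{1\le t\le e}|B_t|\le x\Big)+\Pb\Big(\sup_{|t|\le e}|B_t|\ge 1/x\Big)\le Cx .
\end{equation}
Indeed, cover $[1,e]$ by $Cx^{-1/H}$ intervals of length $x^{1/H}$. Given the increments on one of them, the value at its endpoint has a bounded density by (b). Hence the first probability is at most $Cx^{d-1/H}\le Cx$. The second is bounded by Markov's inequality.

\subsection{Decomposition by scales}\label{sec:layers}
Let $\psi$ be a smooth, even, positive definite function supported in $[-1,1]$, with $\psi(0)=1$. Let $V_i$, $i\in\Z$, be independent smooth stationary Gaussian processes, with independent centered coordinates of covariance
\[
\varrho(t)=k_H\int_{1/e}^1\psi(t/u)\,u^{2H-1}du .
\]
We choose $k_H\asymp1$ so that $2k_H\int_0^\infty(1-\psi(t/u))u^{2H-1}du=|t|^{2H}$. Then we may take
\begin{equation}\label{eq:layers}
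B_t=\sum_{i\in\Z}e^{-iH}\big(V_i(e^it)-V_i(0)\big),
\end{equation}
and the series converges locally uniformly. Define
\[
G_k:=\sum_{i\ge k}e^{-(i-k)H}V_i(0),\qquad
N_k:=|G_k|+\sum_{i<k}e^{-(1-H)(k-i)}\sup_{|t|\le e^{i-k}}\big(|V_i'(t)|+|V_i''(t)|\big).
\]
Let $\Wc_k$ be the $\sigma$-algebra generated by $G_k$, the processes $V_i$ with $i<k$, and the values $V_i(e^it)$ with $i\ge k$ and $|t|\ge2e^{-k}$. It increases with $k$. The variable $N_k$ and the values $B_t$ with $|t|\ge2e^{-k}$ are $\Wc_k$-measurable, and $\E[N_k^2]\le C$. When there are several paths, we apply these definitions to the vector $(B^1,B^2,\dots)$.

The maximal correlation of two jointly Gaussian families is the same whether it is computed with linear or with square integrable functionals \cite{KR}. The next lemma is proved in Section 5.

\begin{lemma}\label{lem:loc}
Let $k\in\Z$, let $j\ge1$ be an integer, and let $B^{\rm in}$ be the restriction of $B$ to $[-e^{-k-j},e^{-k-j}]$.
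\begin{enumerate}
\item[(i)] The maximal correlation of $B^{\rm in}$ and $\Wc_k$ is at most $Ce^{-\beta j}$.
\item[(ii)] The conditional law of $B^{\rm in}$ given $\Wc_k$ is within $Ce^{-\beta j}(1+N_k)$ of its unconditional law, in total variation.
\item[(iii)] $\E[N_{k+j}\mid\Wc_k]\le C+Ce^{-\beta j}N_k$.
\end{enumerate}
\end{lemma}

By scaling and the stationarity of the increments, we obtain the following version of the local independence property of Norros and Saksman \cite{NS}.

\medskip
\noindent\textbf{(LI)} \emph{Let $J$ be an interval of length at most $2$, let $t_0\in J$, and let $S$ be a set at distance at least $r\ge1$ from $J$. Then $\{B_t-B_{t_0}\}_{t\in J}$ and $\{B_t-B_{t_0}\}_{t\in S}$ have maximal correlation at most $Cr^{-\beta}$. Their joint law is within $Cr^{-\beta}$ of the product of their laws, in total variation.}

\subsection{A Gaussian H\"older inequality}
The following result is due to Chen, Dafnis and Paouris \cite[Theorem 1]{CDP}. It is stated there in finite dimensions, and extends by martingale convergence.

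\begin{theorem}\label{thm:cdp}
Let $\mathcal H_1,\dots,\mathcal H_n$ be closed subspaces of a separable Gaussian Hilbert space, and let $\gamma_i\ge1$. Suppose that $\E[(\sum F_i)^2]\le\sum \gamma_i\E[F_i^2]$ whenever $F_i\in\mathcal H_i$. Then $\Pb(\bigcap E_i)\le\prod\Pb(E_i)^{1/\gamma_i}$ for all events $E_i\in\sigma(\mathcal H_i)$.
\end{theorem}

If $\rho_{ij}$ is the maximal correlation of $\mathcal H_i$ and $\mathcal H_j$, the hypothesis holds with $\gamma_i=1+\sum_{j\ne i}\rho_{ij}$.

\subsection{The intersection local time}
Let $Hd<2$ and $\alpha^h(D):=\int_Dp_h(B_s-B_{-t})\,ds\,dt$. For $0<r<R$, condition on the increments of $B$ within $[r,R]$ and within $[-R,-r]$. Then $\alpha^h([r,R]^2)=(p_h*\nu)(B_r-B_{-r})$ for a known finite measure $\nu$, and $B_r-B_{-r}$ has a density by (b). Since $p_h*\nu$ converges almost everywhere, $\alpha^h([r,R]^2)$ has an almost sure limit $\alpha([r,R]^2)$.

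In addition, $\E[\alpha^h(D)]\le\int_D(s+t)^{-Hd}ds\,dt$ for every $D\subset\R_+^2$. Hence $\alpha^h([0,R]^2)$ converges in probability to an integrable limit $\alpha([0,R]^2)$. We write $\alpha=\alpha([0,1]^2)$. By scaling, $\alpha(uD)$ has the law of $u^{2-Hd}\alpha(D)$.

\section{Behavior of the intersection probabilities in one block of scales}
For $P=\{Y,Y'\}\in\Pc$ put $X^P(s,t):=Y_s-Y'_t$. We also use the reference field $X^0(s,t):=B^1_s-B^2_t$, $(s,t)\in\R^2$, built from two independent paths. The density of $X^0(s,t)$ at the origin is
\[
\varphi_0(s,t)=(2\pi)^{-d/2}(|s|^{2H}+|t|^{2H})^{-d/2}.
\]
The corresponding density $\varphi_P$ of $X^P$ is $(2\pi)^{-d/2}(s+t)^{-Hd}$ if the two arms belong to one path, and $\varphi_0$ otherwise. Let $a_P$ and $a_0$ be the values at $H=\frac2d$ of $\int_0^1\varphi_P(s,1-s)ds$ and $\int_0^1\varphi_0(s,1-s)ds$. The substitution $y=(s/(1-s))^{4/d}$ gives a beta integral, which also appears in \cite{BX}:
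\begin{equation}\label{eq:a}
a_0=(2\pi)^{-d/2}\,\frac{d\,\Gamma(d/4)^2}{4\,\Gamma(d/2)},\qquad\text{so that}\qquad \sum_{P\in\Pc}a_P=2a_0\theta .
\end{equation}

Let $D$ be a finite union of closed rectangles. We treat two definitions of its image at once:
\begin{align}
K^P(D)&:=\{x\in\R^d:\ \operatorname{dist}(x,X^P(D))\le\eta\},\label{eq:K}\\
K^P(D)&:=\Big\{x\in\R^d:\ \limsup_{h\to0}\int_Dp_h(X^P(z)-x)\,dz>0\Big\}.\label{eq:Kplus}
\end{align}
In \eqref{eq:K} we now allow any $\eta\ge0$. Definition \eqref{eq:Kplus} is used only when $Hd<2$, and then we put $\eta=0$. In both cases $K^P(D\cup D')=K^P(D)\cup K^P(D')$, the set $K^P(D)$ lies within distance $\eta$ of $X^P(D)$, and it is translated when a constant is added to $X^P$.

Write $K=K^0$, and $Q_z=z+[0,1]^2$ for $z\in\Z^2$. We use $|\cdot|$ also for the volume of a set and for the maximum norm on $\Z^2$. Define
\[
v(r):=r^{-2}\,\E|K([0,r]^2)|,\qquad v:=v(1),\qquad w:=v(1)-v(2),\qquad V^2:=\E\big[|K(Q_0)|^2\big].
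\]
By subadditivity, $v(2r)\le v(r)$. Two distinct unit squares that touch lie in a square of side two, and therefore
\begin{equation}\label{eq:touch}
\E|K(Q_0)\cap K(Q_z)|\le4w,\qquad |z|=1 .
\end{equation}

Let $\ve$ be a small parameter and $\lambda:=\log(1/\ve)$. Let $m$ be the least power of two with $m^{-\beta/2}\le\ve^4$, so that $\log m\asymp\lambda$. In the next three lemmas we assume that
\begin{equation}\label{eq:stand}
2-Hd\le\ve,\qquad \eta\le m^{-H},\qquad v\ge c\ve ,
\end{equation}
and $R,n$ denote integers larger than $m$ and at most $\exp(4\ve^{-1/2})$. Note that $\ve^4\le Cv^2\le CV^2$ and $v\le C$. If $\prec$ is the lexicographic order, then
\begin{equation}\label{eq:sums}
\sum_{Q_z\subset[m,R]^2}\varphi_P(z)=a_P\log\frac Rm+O(1),\qquad \sum_{z\prec0,\ |z|\le n}\varphi_0(z)=2a_0\log n+O(1).
\end{equation}
For $Hd=2$ this follows by comparison with integrals of functions homogeneous of degree $-2$. Changing $H$ multiplies each term by $1+O(\ve\log(2|z|))$, which changes the sums by $O(1)$.

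\begin{lemma}\label{lem:vol}
We have $V^2\le v(1/m)^2+C\ve^4$, and
\begin{equation}\label{eq:far}
\E|K(Q_0)\cap K(Q_z)|\le(1+C|z|^{-2\beta})\,\varphi_0(z)\,V^2,\qquad|z|\ge2 .
\end{equation}
\end{lemma}

\begin{proof}
Divide $Q_0$ into $m^2$ equal squares $D_i$. Then $|K(Q_0)|\le\sum_i|K(D_i)|$. This sum has mean $v(1/m)$, and each term has $L^2$ norm at most $Cm^{-Hd}\le Cm^{-2}$. If two squares are $m^{-1/2}$ apart in both coordinates, the corresponding terms have correlation at most $Cm^{-\beta/2}$, by (LI) and scaling. The other pairs form a fraction at most $Cm^{-1/2}$ of all pairs. Hence the sum has variance at most $C\ve^4$, which proves the first claim.

For the second, condition on the increments of $B^1$ and $B^2$ within each of the corresponding sides of $Q_0$ and $Q_z$. This determines $K(Q_0)$ and $K(Q_z)-X^0(z)$. By Fubini's theorem and the Cauchy--Schwarz inequality, the left side of \eqref{eq:far} is at most $V^2$ times the maximum of the conditional density of $X^0(z)$. By (LI), the conditioning lowers the variance of each coordinate of $X^0(z)$ by at most $C|z|^{2H-2\beta}$. This gives \eqref{eq:far} for large $|z|$. For the remaining $z$, one side of $Q_z$ is at distance at least one from $[0,1]$. Fact (b), with a bump around that side, bounds the conditional variance from below.
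\end{proof}

\begin{lemma}\label{lem:hit}
Let $\Pi(R)$ be the probability that $0\in K^P([m,R]^2)$ for some $P\in\Pc$. Then
\[
\frac{v\,\big(2a_0\theta\log(R/m)-C\big)}{1+C(w+V^2\log R)/v}\le\Pi(R)\le v\,\big(2a_0\theta\log(R/m)+C\big).
\]
\end{lemma}

\begin{proof}
A \emph{tile} is a couple $(P,z)$ with $P\in\Pc$ and $Q_z\subset[m,R]^2$. Its two sides are unit time intervals on two different arms. The tile is \emph{hit} if $0\in K^P(Q_z)$. Let $\mathcal N$ be the number of tiles that are hit, and let $\Sigma$ be the sum of $\varphi_P(z)$ over all tiles.

\medskip\noindent\textit{Step 1: one tile.} Condition on the increments within the two sides. This determines $\widetilde K:=K^P(Q_z)-X^P(z)$, which lies in a centered ball whose radius has bounded moments of all orders. By (LI), the law of these increments is within $Cm^{-\beta}$ of their law for two independent paths. The Cauchy--Schwarz inequality then gives
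\begin{equation}\label{eq:transfer}
\E|\widetilde K|=v+O(\ve^4),\qquad \E\big[|\widetilde K|^2\big]\le V^2+C\ve^4\le CV^2 .
\end{equation}
Let $\sigma^2\ge m^{2H}$ be the variance of a coordinate of $X^P(z)$, and let $M$ be the conditional mean of $X^P(z)$. By (LI), $\E|M|^2\le Cm^{-2\beta}\sigma^2$. Hence the conditional density of $X^P(z)$ at $-x$ is
\[
\varphi_P(z)\big(1+O(m^{-2\beta}+\sigma^{-2}|x+M|^2)\big).
\]
Integrating over $x\in\widetilde K$ and taking expectations, we see that the tile is hit with probability $\varphi_P(z)(v+O(\ve^4))$. By \eqref{eq:a}, \eqref{eq:stand} and \eqref{eq:sums},
\begin{equation}\label{eq:first}
\E[\mathcal N]=(v+O(\ve^4))\,\Sigma=v\big(2a_0\theta\log(R/m)+O(1)\big).
\end{equation}
This proves the upper bound.

\medskip\noindent\textit{Step 2: two tiles.} Let $(P,z)\ne(P',z')$. For each side of the second tile, take the smaller of its distance to the origin and its distance to the side of the first tile on the same arm, if there is one. Let $\Delta$ be the larger of these two integers.

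Suppose that $\Delta\ge1$, and condition on the increments within each of the four sides. Around the side of the first tile that is farthest from the origin, place a bump of width comparable to $|z|$, supported on that arm. At most one other side lies on this arm, so we can choose the bump to be constant on all four sides. By (b), the coordinates of $X^P(z)$ have conditional variance at least $c|z|^{2H}$.

Next take a bump of width comparable to $\Delta$ which equals one on the side that attains $\Delta$, and vanishes at the origin and on the other three sides. It shows that the coordinates of $X^{P'}(z')$ have variance at least $c\Delta^{2H}$ when we condition on $X^P(z)$ as well. Thus the joint conditional density of the two vectors is at most $C\varphi_P(z)\Delta^{-Hd}$. By \eqref{eq:transfer}, both tiles are hit with probability at most $C\varphi_P(z)\Delta^{-Hd}V^2$. For a given first tile and $u\ge1$, at most $Cu^2$ tiles have $\Delta\le u$. Therefore the sum of $\Delta^{-Hd}$ over the second tile is at most $C\log R$.

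If $\Delta=0$, then $P=P'$ and both tiles lie in a square of side two. Condition on the increments within the sides of this square. By (b), (LI) and \eqref{eq:touch}, both tiles are hit with probability at most
\[
C\varphi_P(z)\,\E|K^P(Q_z)\cap K^P(Q_{z'})|\le C\varphi_P(z)(w+\ve^4).
\]
Altogether, $\E[\mathcal N(\mathcal N-1)]\le C\Sigma\,(w+V^2\log R)$. The lower bound follows from \eqref{eq:first} and $\Pb(\mathcal N\ge1)\ge\E[\mathcal N]^2/\E[\mathcal N^2]$.
\end{proof}

We can now compare the volumes at two scales.

\begin{lemma}\label{lem:flow}
If $n\ge m^3$, then
\[
\frac{v^2\big(2a_0\log(n/m^2)-C\big)}{1+C(w+V^2\log n)/v}-C\ve^4\le v-v(n)\le Cw+V^2(2a_0\log n+C).
\]
\end{lemma}

\begin{proof}
Define
\[
\Psi(R):=\E\Big|K(Q_0)\cap\bigcup_{z\prec0,\ |z|\le R}K(Q_z)\Big| .
\]
Add the images of the unit squares of $[0,n]^2$ one at a time, in lexicographic order. Each contributes its volume minus its overlap with the earlier ones. Since $X^0$ has stationary increments, we obtain, for $2R\le n$,
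\begin{equation}\label{eq:levy}
(1-2R/n)^2\,\Psi(R)\le v-v(n)\le\Psi(n).
\end{equation}
The upper bound in the lemma now follows from \eqref{eq:touch}, \eqref{eq:sums} and \eqref{eq:far}.

For the lower bound, take $R=\lfloor n/m\rfloor$ and $D=[-R,-m]\times\{t:m\le|t|\le R\}$. Then
\[
\Psi(R)\ge\int_{\R^d}\Pb\big(x\in K(Q_0),\ x\in K(D)\big)\,dx .
\]
The function $q(x):=\Pb(x\in K(Q_0))$ has integral $v$ and is at most $Ce^{-c|x|^2}$. By (LI), the integrand is at least $q(x)\Pb(x\in K(D))-Cm^{-\beta}q(x)^{1/2}$. Let $\chi$ be a bump supported in $[-1,1]$ with $\chi(0)=1$. Shifting $B^1$ by $x(1-\chi(\cdot/m))$ and using (a) and (c), we get
\[
\Pb(x\in K(D))\ge\Pb(0\in K(D))-C|x|m^{-H}.
\]
Hence $\Psi(R)\ge v\,\Pb(0\in K(D))-C\ve^4$. The last probability is $\Pi(R)$ for two pairs of independent arms, and for this family $\theta=1$. Apply Lemma \ref{lem:hit} and then \eqref{eq:levy}, in which the prefactor is $1-O(\ve^4)$.
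\end{proof}

\begin{proposition}\label{prop:vol}
\begin{enumerate}
\item[(i)] If $\ve=2-Hd>0$ is small and $\eta=0$, then $2a_0v(1)=\ve+O(\ve^{3/2}\lambda)$.
\item[(ii)] If $Hd=2$, $\eta=1$ and $\ve=1/\log r>0$ is small, then $2a_0v(r)=\ve+O(\ve^{3/2}\lambda)$.
\end{enumerate}
In both cases \eqref{eq:stand} holds, and
\begin{equation}\label{eq:reg}
w\le C\ve v,\qquad V^2\le v^2(1+C\ve\lambda).
\end{equation}
In case \textup{(ii)}, these last assertions refer to the rescaling that turns the time $r$ into $1$, and they hold for any $\ve\asymp1/\log r$.
\end{proposition}

\begin{proof}
We begin with a consequence of \eqref{eq:stand} and \eqref{eq:reg}. For $\log n\asymp\ve^{-1/2}$, Lemma \ref{lem:flow} gives
\begin{equation}\label{eq:flow1}
\frac{v^2(2a_0\log n-C\lambda)}{1+C\ve+Cv\log n}\le v-v(n)\le v^2(2a_0\log n+C).
\end{equation}
If in addition $v\le C\ve$, then
\begin{equation}\label{eq:flow2}
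v-v(n)=v^2\big(2a_0\log n+O(\lambda)\big).
\end{equation}

\noindent\textit{Proof of (i).} We have $\int_{Q_0^2}\varphi_0(z-z')\,dz\,dz'\le C/\ve$. By Plancherel's theorem, the occupation measure of $X^0$ on $Q_0$ has a density $f$ with $\E\int f^2\le C/\ve$. For both definitions of $K$, this density vanishes almost everywhere outside $K(Q_0)$. Hence $1=(\E\int f)^2\le v\,\E\int f^2$, and $v\ge c\ve$.

Scaling gives $v(r)=r^{-\ve}v$. Together with Lemma \ref{lem:vol}, this proves \eqref{eq:reg}. Take $n=\lceil\exp(\ve^{-1/2})\rceil$, so that $v-v(n)=v(\ve\log n+O(\ve))$. The left inequality in \eqref{eq:flow1} forces $v\log n\le C\ve^{1/2}$, that is, $v\le C\ve$. Then \eqref{eq:flow2} reads
\[
\ve\log n+O(\ve)=v\big(2a_0\log n+O(\lambda)\big),
\]
which is the claim.

\medskip\noindent\textit{Proof of (ii).} Fix $r_0\in[1,2]$ and put $u_k:=v(r_02^k)$. This sequence is bounded and nonincreasing, and our estimates are uniform in $r_0$. We \emph{work at level $k$} when we rescale the time $r=r_02^k$ to $1$. Since $Hd=2$, this turns $\eta$ into $r^{-H}$ and $v(2^i)$ into $u_{k+i}$.

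At level $k$, let $f$ be the convolution of the occupation measure with the uniform density on the ball of radius $\eta$. Then
\[
\E\int f^2\le C\int_{Q_0^2}\min(\eta^{-d},|z-z'|^{-2})\,dz\,dz'\le Ck .
\]
As before, $u_k\ge c/k$. Thus \eqref{eq:stand} holds at level $k$ whenever $k$ is large and $\ve\asymp1/k$.

Next we show that $u_k\le C/k$. Take $\ve=1/k$ and write $m=2^j$, so that $j\asymp\log k$. At a level $i\in[k/2,k]$, Lemma \ref{lem:vol} gives $V^2\le2u_{i-j}^2$. If $u_{i-j}\le2u_i$, then Lemma \ref{lem:flow}, with $n=m^3$ and the trivial bound $w\le v$, yields
\[
u_i-u_{i+3j}\ge c\,u_i\min(ju_i,1).
\]
So across each window $[i-j,i+3j]$, either $u$ decreases by a fixed factor or $1/u$ increases by at least $cj$. There are at least $ck/j$ disjoint windows in $[k/2,k]$. The first alternative occurs in at most $C\log k$ of them, because $u_k\ge c/k$. Hence $1/u_k\ge ck$.

We now show that $u_k-u_{k+1}\le Ck^{-2}$. Work at level $k-j$, where $V\le C/k$. The quantity $4m^2(u_k-u_{k+1})$ is at most the sum of $\E|K(D)\cap K(D')|$ over the six pairs of quarters $D,D'$ of $[0,2m]^2$. The unit squares along the boundary of $D$ contribute at most $4mv$ to such a term. By \eqref{eq:far}, the others contribute at most
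\[
CV^2\sum_{Q_z\subset D,\ Q_{z'}\subset D'}|z-z'|^{-2}\le Cm^2V^2 .
\]
This proves the bound. Together with Lemma \ref{lem:vol}, it gives \eqref{eq:reg} at level $k$.

Finally, apply \eqref{eq:flow2} with $n=2^{l}$ and $l=\lfloor\sqrt k\rfloor$. Since $u_k/u_{k+l}=1+O(l/k)$, we get
\[
1/u_{k+l}-1/u_k=2a_0\,l\log2+O(\log k).
\]
Summing $O(\sqrt k)$ such increments and using monotonicity, we conclude that $1/u_k=2a_0k\log2+O(\sqrt k\log k)$. This is (ii).
\end{proof}

From now on we write $\ve(T):=2-Hd$ if $Hd<2$, and $\ve(T):=1/\log T$ if $Hd=2$.

\begin{proposition}\label{prop:block}
If $\ve=\ve(T)>0$ is small and $1\le\ell\le3\ve^{-1/2}$, then
\[
1-\Pb\big(A(T,e^\ell T)\big)=\theta\ve\ell+O(\ve\lambda).
\]
If $Hd<2$, we also have $\Pb\big(\alpha([T,e^\ell T]^2)>0\big)=\kappa_d\,\ve\ell+O(\ve\lambda)$.
\end{proposition}

\begin{proof}
Rescale the time $T/m$ to $1$. Apply Lemma \ref{lem:hit} with $R=\lfloor me^\ell\rfloor$ and with $R=\lceil me^\ell\rceil$. By Proposition \ref{prop:vol}, the denominator there is $1+O(\ve^{1/2})$, and $2a_0v=\ve+O(\ve^{3/2}\lambda)$. The two claims correspond to the definitions \eqref{eq:K} and \eqref{eq:Kplus}.
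\end{proof}

\section{Proof of Theorems \ref{thm:sub}, \ref{thm:crit}, \ref{thm:dim} and \ref{thm:tail}}

\noindent\textbf{Proof of Theorems \ref{thm:sub} and \ref{thm:crit}}

Starting from an integer $\tau_0$, define
\[
\ve_i:=\ve(e^{\tau_i}),\quad\lambda_i:=\log(1/\ve_i),\quad\ell_i:=\lceil\ve_i^{-1/2}\rceil,\quad g_i:=\lceil8\lambda_i/\beta\rceil,\quad\tau_{i+1}:=\tau_i+\ell_i .
\]
We assume that $\ve_0>0$ is small. Then $\ve_{i+1}\asymp\ve_i$, and $g_i$ is much smaller than $\ell_i$. We will prove that, for every $n$,
\begin{equation}\label{eq:main}
\Big|\log\Pb\big(A(e^{\tau_0},e^{\tau_n})\big)+\theta\sum_{i<n}\ve_i\ell_i\Big|\le C\sum_{i<n}\ve_i\lambda_i .
\end{equation}

\noindent\textit{Step 1: the upper bound.} Let $\mathcal H_i$ be spanned by the coordinates of all the arms at the times in $[e^{\tau_i},e^{\tau_{i+1}-g_i}]$. By Lemma \ref{lem:loc}(i), for $i<j$,
\[
\rho_{ij}\le C\exp\big(-\beta(\tau_j-\tau_{i+1}+g_i)\big).
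\]
Hence Theorem \ref{thm:cdp} applies with $\gamma_i=1+\ve_i$. Take for $E_i$ the event $A(e^{\tau_i},e^{\tau_{i+1}-g_i})$. By Proposition \ref{prop:block},
\[
\Pb\big(A(e^{\tau_0},e^{\tau_n})\big)\le\prod_{i<n}\big(1-\theta\ve_i\ell_i+C\ve_i\lambda_i\big)^{1/(1+\ve_i)},
\]
which is one half of \eqref{eq:main}.

\medskip\noindent\textit{Step 2: the lower bound.} Put $\mathcal F_i:=\Wc_{1-\tau_i}$, so that $\mathcal F_{i+1}\subset\mathcal F_i$. We now let $E_i\in\mathcal F_i$ be the union of the following three events.
\begin{enumerate}
\item[(E1)] If $Hd=2$, the complement of $A(e^{\tau_i},e^{\tau_{i+1}+g_i})$. If $Hd<2$, the event that $|X^P(s,t)|\le\delta(s\vee t)^H$ for some $P\in\Pc$ and $s,t\in[e^{\tau_i},e^{\tau_{i+1}+g_i}]$.
\item[(E2)] The inequalities $\ve(t)^3t^H\le|Y_t|\le\ve(t)^{-3}t^H$ fail for some arm $Y$ and some $t\in[e^{\tau_i},e^{\tau_{i+1}}]$.
\item[(E3)] $N_{1-\tau_i}>\ve_i^{-2}$.
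\end{enumerate}
When $Hd<2$, the probability of (E1) does not depend on $i$, and it decreases to the probability of an intersection as $\delta\downarrow0$. We fix $\delta=\delta(H)\in(0,\ve_0^3/2]$ so that the difference is at most $\ve_0$. In both cases, (E1) has probability at most $\theta\ve_i\ell_i+C\ve_i\lambda_i$, by Proposition \ref{prop:block}. By \eqref{eq:trans} and Markov's inequality, (E2) and (E3) have probability at most $C\ve_i^2$.

If none of $E_0,\dots,E_{n-1}$ occurs, then $A(e^{\tau_0},e^{\tau_n})$ does. To see this, let $s\le t\le e^{\tau_n}$ with $s\in[e^{\tau_i},e^{\tau_{i+1}}]$. The case $t\le e^{g_i}s$ is covered by (E1). Otherwise, since $\ve(t)^3t^H$ increases and $e^{Hg_i}\ge\ve_i^{-24}$, we have $\ve(t)^3t^H\ge2\ve(s)^{-3}s^H$. The failure of (E2) then gives
\begin{equation}\label{eq:long}
|Y_t-Y'_s|\ge\tfrac12\,\ve(t)^3t^H>\eta .
\end{equation}

The events (E1) and (E2) in $E_i$ involve only times up to $e^{\tau_{i+1}+g_i}$. This is at least $\ell_i/2$ logarithmic scales below $e^{\tau_{i+2}-1}$. Off $E_{i+2}$ we have $N_{1-\tau_{i+2}}\le C\ve_i^{-2}$. We apply Lemma \ref{lem:loc}(ii) to (E1) and (E2), and Lemma \ref{lem:loc}(iii) with Markov's inequality to (E3). This yields
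\begin{equation}\label{eq:cond}
\Pb(E_i\mid\mathcal F_{i+2})\le\pi_i:=\theta\ve_i\ell_i+C\ve_i\lambda_i\qquad\text{on }E_{i+2}^c .
\end{equation}
We also have $\Pb(E_i)\le\pi_i$. Let $q_i:=\Pb(\bigcap_{i\le j<n}E_j^c)$, with $q_n=q_{n+1}=1$. Then
\[
q_i\ge q_{i+1}-\Pb\Big(E_i\cap\bigcap_{i+2\le j<n}E_j^c\Big)\ge q_{i+1}-\pi_i\,q_{i+2}.
\]
By downward induction on $i$,
\begin{equation}\label{eq:lll}
q_i\ge\Big(1-\frac{\pi_i}{1-2\pi_{i+1}}\Big)q_{i+1}\ge(1-2\pi_i)\,q_{i+1}.
\end{equation}
Since $\pi_i\le C\ve_i^{1/2}$, the first inequality gives $\log q_0\ge-\sum_{i<n}(\pi_i+C\ve_i)$. This completes the proof of \eqref{eq:main}.

\medskip\noindent\textit{Step 3: conclusion.} Let $Hd<2$ and $\phi(l):=-\log\Pb(A(1,e^l))$. Apply Theorem \ref{thm:cdp} to $n$ blocks of logarithmic length $l$ separated by gaps of length $g\ge1$. We obtain $\phi(n(l+g))\ge n\phi(l)/(1+Ce^{-\beta g})$. As $\phi$ is nondecreasing,
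\[
\liminf_{L\to\infty}\frac{\phi(L)}L\ge\frac{\phi(l)}{(l+g)(1+Ce^{-\beta g})}.
\]
Take the upper limit in $l$, and then let $g\to\infty$. This shows that $\zeta_\Pc$ exists. Its expansion follows on dividing \eqref{eq:main}, with $\tau_0=0$, by $\tau_n=n\ell_0$.

Now let $Hd=2$. Then $\ve_i=1/\tau_i$ and $\sqrt{\tau_{i+1}}\ge\sqrt{\tau_i}+\frac13$. Therefore $\sum_i\ve_i\lambda_i\le C$ and $\ve_i\ell_i=\log(\tau_{i+1}/\tau_i)+O(\ve_i)$. So \eqref{eq:main} says that $\Pb(A(e^{\tau_0},e^{\tau_n}))\asymp(\tau_0/\tau_n)^\theta$. Since $\tau_{i+1}\le2\tau_i$, monotonicity in $S$ and $T$ gives Theorem \ref{thm:crit}. \qed

\medskip
In the remaining proofs, $\ve=2-Hd>0$ is small and $\Pc$ consists of the pair formed by the two arms of $B$. We take $\tau_0=0$ and write $\ell=\ell_0$ and $g=g_0$. For $L\ge0$ define
\begin{equation}\label{eq:RL}
R_L:=\big\{|B_s-B_{-t}|\ge\delta(s\vee t)^H\ \text{ for all }s,t\ge0\text{ with }e^{-L}\le s\vee t\le1\big\}.
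\end{equation}
We claim that, with $\bar\zeta:=\kappa_d\ve+C\ve^{3/2}\lambda$,
\begin{equation}\label{eq:robust}
\Pb\big(R_L\cap\{\alpha([0,e^{-L}]^2)\le C_He^{-\ve L}\}\big)\ge c_He^{-\bar\zeta L}.
\end{equation}
Let $E$ be the event that $\sup_{|t|\le1}|B_t|>\ve^{-3}$ or $\alpha([0,e^g]^2)>C_H$, where $C_H$ is chosen so that $\Pb(E)\le\frac18$. As in \eqref{eq:cond}, $\Pb(E\cap\bigcap_{2\le j<n}E_j^c)\le q_2/4$, and this is at most $q_0/2$ by \eqref{eq:lll}. Hence none of $E,E_0,\dots,E_{n-1}$ occurs with probability at least $\frac12e^{-\bar\zeta n\ell}$.

On this event, (E1) and \eqref{eq:long} give $|B_s-B_{-t}|\ge\delta(s\vee t)^H$ for $s,t\in[1,e^{n\ell}]$. The proof of \eqref{eq:long} also applies when $s\wedge t\le1$ and $e^g\le s\vee t\le e^{n\ell}$. Take $n=\lceil(L+g)/\ell\rceil$ and rescale time by $e^{-L-g}$ to obtain \eqref{eq:robust}.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:dim}}

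Let $\mathcal D(J)$ be the dimension of the set of local cut times in a bounded open interval $J\neq\emptyset$. It increases with $J$, and its law does not depend on $J$. Hence, almost surely, it takes the same value on all intervals with rational endpoints, and so on all intervals. This value is invariant under $B\mapsto e^HB_{\cdot/e}$, which shifts the i.i.d. sequence $(V_i)$. It is therefore deterministic.

Fix $r>0$, and let $x<r/4$. Suppose that $[t,t+x]$ contains a local cut time with radius $r$. Then $B([t-r/2,t-2x])$ and $B([t+2x,t+r/2])$ are disjoint, which has probability $x^{\zeta_\Pc+o(1)}$. Covering $J$ by intervals of length $x$ and taking expectations, we get $\mathcal D(J)\le1-\zeta_\Pc$.

On the other hand, \eqref{eq:robust} and Lemma \ref{lem:cantor} below give $\mathcal D(J)\ge1-\bar\zeta$. We conclude by Theorem \ref{thm:sub}. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:tail}}

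On $R_L$ we have $\alpha=\alpha([0,e^{-L}]^2)$. So \eqref{eq:robust} gives $\Pb(\alpha\le x)\ge c_Hx^{\bar\zeta/\ve}$, which is the lower bound.

For the upper bound, let $D:=[1,e^{\ell-g}]^2$. By Proposition \ref{prop:block}, there is $x_0=x_0(H)>0$ such that
\[
\Pb(\alpha(D)\le x_0)\le1-\kappa_d\,\ve\ell+C\ve\lambda .
\]
If $\alpha\le x_0e^{-\ve n\ell}$, then $\alpha(e^{-i\ell}D)\le x_0e^{-\ve i\ell}$ for $i=1,\dots,n$. By scaling, each of these events has the probability just estimated. As in Step 1, Theorem \ref{thm:cdp} gives
\[
\Pb(\alpha\le x_0e^{-\ve n\ell})\le\exp\big(-\ve n\ell\,(\kappa_d-C\ve^{1/2}\lambda)\big).
\]
The result follows by monotonicity in $x$. \qed

\section{Technical lemmas}

\begin{proof}[Proof of Lemma \ref{lem:loc}]
By scaling we take $k=0$, and we treat one coordinate at a time. Write $B=J+F$, where $J$ and $F$ are the parts of \eqref{eq:layers} with $i<0$ and $i\ge0$. Since $\varrho$ is supported in $[-1,1]$, the family $\{V_i(t):i\ge0,\ |t|\le e^i\}$ is independent of all the generators of $\Wc_0$ other than $G_0$. This family determines $G_0$, and also $F$ on $[-1,1]$.

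By stationarity, $\E[F(t)G_0]=-\frac12\E[F(t)^2]$. Hence, for $|t|\le1$,
\[
\Phi(t):=\E[B_t\mid\Wc_0]=J(t)-\frac{|t|^{2H}-\E[J(t)^2]}{2\,\E[G_0^2]}\,G_0 .
\]
On $[-1,1]$ we have $|J'|+|J''|\le N_0$, and $\E[J(t)^2]$ has two bounded derivatives. By \eqref{eq:cm}, with $r=e^{-j}$,
\begin{equation}\label{eq:Phi}
\|\Phi\|_{[-r,r]}\le Cr^\beta N_0 .
\end{equation}
For $\mu$ of mass zero supported in $[-r,r]$, the conditional expectation of $\int B\,d\mu$ is $\int\Phi\,d\mu$. By \eqref{eq:Phi}, its variance is at most $Cr^{2\beta}$ times that of $\int B\,d\mu$. This proves (i).

For (ii) we may assume that $j$ is large. The process $B-\Phi$ is independent of $\Wc_0$. By (i), its linear functionals on $[-r,r]$ have at least half the variance of those of $B$. Its Cameron--Martin norm there is thus at most $\sqrt2\,\|\cdot\|_{[-r,r]}$. By (a) and \eqref{eq:Phi}, the conditional law of $B^{\rm in}$ is within $Cr^\beta N_0$ of the law of $B-\Phi$ on $[-r,r]$. Taking expectations, the unconditional law is within $Cr^\beta$ of the same law.

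For (iii), the terms of $N_j$ with $i<0$ sum to at most $e^{-(1-H)j}N_0$. For $i\ge0$ and $|t|\le e^i$, write
\[
V_i(t)=V_i^\perp(t)+e^{-iH}\varrho(t)\,G_0/\E[G_0^2],
\]
where $V_i^\perp$ is independent of $\Wc_0$ and has bounded expected norm in $C^2([-1,1])$. The rest of $N_j$ therefore has conditional expectation at most
\[
C+C|G_0|\Big(\sum_{0\le i<j}e^{-(1-H)(j-i)-iH}+\sum_{i\ge j}e^{-(i-j)H-iH}\Big)\le C+Ce^{-\beta j}N_0 .\qedhere
\]
\end{proof}

The last lemma builds cut times from the events \eqref{eq:RL}. We look for a block of scales that begins and ends in nearly the same configuration, so that independent copies of it can be joined. The final step is the second moment method for a multiplicative martingale in the sense of Kahane \cite{Ka}. The constants in this proof may depend on all the parameters that have been fixed.

\begin{lemma}\label{lem:cantor}
Suppose that $\delta>0$, $0<\bar\zeta<1$ and $\Pb(R_L)\ge ce^{-\bar\zeta L}$ for all $L$. Let $0<u<1-\bar\zeta$. Then, with positive probability, the set of $t\in[0,1]$ such that $B([t-1,t))\cap B((t,t+1])=\emptyset$ has dimension at least $u$.
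\end{lemma}

\begin{proof}
Put $Zx(t):=e^Hx(t/e)$ and $U_i:=V_i-V_i(0)$. Define
\[
J_k:=\sum_{i<k}Z^{k-i}U_i,\qquad F_k:=\sum_{i\ge k}Z^{k-i}U_i,\qquad Y_{k,l}:=\sum_{k\le i<k+l}Z^{k-i}U_i .
\]
Then
\begin{equation}\label{eq:rec}
Z^kB=J_k+F_k,\qquad J_{k+l}=Z^l(J_k+Y_{k,l}),\qquad F_k=Y_{k,l}+Z^{-l}F_{k+l}.
\end{equation}
We use the seminorms
\[
\|x\|_-:=\sup_{0<|t|\le1}\frac{|x(t)|}{|t|^{H+\beta}},\qquad\|x\|_+:=\sup_{t\in\R}\frac{|x(t)|}{(1\vee|t|)^{H-\beta}} .
\]
They satisfy $\|Zx\|_-\le e^{-\beta}\|x\|_-$ and $\|Z^{-1}x\|_+\le e^{-\beta}\|x\|_+$. Moreover,
\begin{equation}\label{eq:pert}
\sup_{|t|\le r}|x(t)+Z^{-l}y(t)|\le(\|x\|_-+\|y\|_+)\,r^H,\qquad e^{-l}\le r\le1 .
\end{equation}
Fix $\zeta'\in(\bar\zeta,1-u)$, and $\sigma>0$ with $(1-\sigma)\zeta'>\bar\zeta$. Put $\rho:=\delta/40$.

\medskip\noindent\textit{Step 1: finitely many configurations.} The variables
\[
\xi_i:=\sup_{t\in\R}\frac{|U_i(t)|+|U_i'(t)|}{(1\vee|t|)^{H-2\beta}}
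\]
are i.i.d. and have Gaussian tails. Let $\Xi_k:=\sum_ie^{-\beta|i-k|}\xi_i$. By independence, $\E[\exp(\sum_{k=0}^L\Xi_k)]\le e^{CL}$ for $L\ge1$. Call $k$ \emph{regular} if $\Xi_k\le M$. We choose $M$ so large that, outside an event of probability $e^{-L}$, at most $\sigma L$ integers in $[0,L]$ fail to be regular.

If $k$ is regular, then $J_k$ is $M$-Lipschitz on $[-1,1]$ and vanishes at $0$, and
\begin{equation}\label{eq:growth}
|F_k(t)|\le M(1\vee|t|)^{H-2\beta}.
\end{equation}
Furthermore, the terms of $F_k$ with $i\ge k+n$ have total norm $\|\cdot\|_+$ at most $Me^{-\beta n}$, and the other terms have bounded derivatives on compact sets. By the Arzel\`a--Ascoli theorem, the possible values of $(J_k,F_k)$ form a totally bounded set. So there are finitely many pairs $(a,f)$, called \emph{types}, with $f$ obeying \eqref{eq:growth}, such that every regular $k$ can be assigned a type with
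\[
\|J_k-a\|_-\le\rho,\qquad\|F_k-f\|_+\le\rho .
\]
We discard the types with $\Pb(\|J_0-a\|_-\le\rho)=0$, which almost surely do not occur.

\medskip\noindent\textit{Step 2: a block that returns to its type.} For a type $(a,f)$ and $l\ge1$, let $\Yc(a,f,l)$ be the set of continuous functions $y$ such that
\begin{enumerate}
\item[(Y1)] $\|Z^l(a+y)-a\|_-\le2\rho$;
\item[(Y2)] $\|y+Z^{-l}f-f\|_+\le2\rho$;
\item[(Y3)] $x=a+y+Z^{-l}f$ satisfies $|x(s)-x(-t)|\ge\frac\delta2(s\vee t)^H$ for all $s,t\ge0$ with $e^{-l}\le s\vee t\le1$.
\end{enumerate}
Suppose that $R_L$ occurs, and that $k$ and $k+l$ are regular integers of type $(a,f)$ in $[0,L]$. Then $Y_{k,l}\in\Yc(a,f,l)$, by \eqref{eq:rec} and \eqref{eq:pert}.

We claim that, for some type and arbitrarily large $l$,
\begin{equation}\label{eq:efficient}
q:=\Pb\big(Y_{0,l}\in\Yc(a,f,l)\big)\ge e^{-\zeta'l}.
\end{equation}
If not, all these probabilities are at most $Ce^{-\zeta'l}$. Join the first regular integer in $[0,L]$ to the last one of the same type, move to the next regular integer, and repeat. This produces a bounded number of disjoint intervals, which contain all the regular integers. Outside the exceptional event of Step 1, their total length is at least $(1-\sigma)L-C$. There are polynomially many choices for the intervals and their types, and disjoint intervals use independent layers $U_i$. Thus
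\[
\Pb(R_L)\le CL^Ce^{-(1-\sigma)\zeta'L}+e^{-L},
\]
contrary to the hypothesis. We fix a type and an $l$ that satisfy \eqref{eq:efficient} and $e^{-\beta l}\le\frac12$, and write $\Yc=\Yc(a,f,l)$.

\medskip\noindent\textit{Step 3: joining the blocks.} A superscript $t$ will indicate the objects built from the layers $V_i(e^it+\cdot)$, which represent $B_{t+\cdot}-B_t$. Suppose that
\begin{equation}\label{eq:good}
\|J_0^t-a\|_-\le4\rho\qquad\text{and}\qquad Y^t_{jl,l}\in\Yc\quad\text{for all }j\ge0 .
\end{equation}
By \eqref{eq:rec}, (Y1) and induction, $\|J^t_{jl}-a\|_-\le4\rho$ for all $j\ge0$. By (Y2) and the telescoping identity
\[
F^t_{jl}-f=\sum_{n\ge0}Z^{-nl}\big(Y^t_{(j+n)l,l}+Z^{-l}f-f\big),
\]
we also have $\|F^t_{jl}-f\|_+\le4\rho$. Applying (Y3) and \eqref{eq:pert} in each block, we get
\[
|B_{t+s}-B_{t-s'}|\ge\big(\tfrac\delta2-16\rho\big)(s\vee s')^H=\tfrac{\delta}{10}(s\vee s')^H,\qquad s,s'\in[0,1].
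\]
So $t$ belongs to the set in the statement.

\medskip\noindent\textit{Step 4: the second moment.} Since $J_0$ is continuously differentiable, there is $t_0\in(0,1]$ such that the first condition in \eqref{eq:good} holds for all $t\in[0,t_0]$ with positive probability. This event is independent of the decreasing compact sets
\[
\mathcal C_n:=\{t\in[0,t_0]:\ Y^t_{jl,l}\in\Yc\text{ for }0\le j<n\}.
\]
The measures $\mu_n(dt):=q^{-n}\mathbf 1_{\mathcal C_n}(t)\,dt$ have expected mass $t_0$.

For $T\ge1$, let $\Yc_T\supset\Yc$ be obtained by taking the supremum in (Y2) only over $[-T,T]$. Membership in $\Yc_T$ depends only on the restriction to $[-T,T]$. By \eqref{eq:growth} and Markov's inequality,
\[
\Pb(Y_{0,l}\in\Yc_T)\le q+\Pb\big(\xi_0+\dots+\xi_{l-1}+2M>2\rho T^\beta\big)\le q(1+CT^{-\beta}).
\]
Let $s\ne t$ and $T_j:=e^{jl}|t-s|/3$. If $T_j\ge1$, the restrictions of $Y^s_{jl,l}$ and $Y^t_{jl,l}$ to $[-T_j,T_j]$ are independent. So both functions lie in $\Yc$ with probability at most $q^2(1+CT_j^{-\beta})^2$. If $T_j<1$, we bound this probability by $q$. Different values of $j$ are independent, and \eqref{eq:efficient} gives
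\[
q^{-2n}\,\Pb(s,t\in\mathcal C_n)\le C|t-s|^{-\zeta'}.
\]
Since $u+\zeta'<1$, the masses of $\mu_n$ are bounded in $L^2$, and the energies $\iint|t-s|^{-u}\mu_n(ds)\mu_n(dt)$ are bounded in $L^1$. By the Paley--Zygmund and Markov inequalities, with positive probability infinitely many $\mu_n$ have mass at least $t_0/2$ and energy below a fixed constant. A weak limit of these is a nonzero measure of finite energy carried by $\bigcap_n\mathcal C_n$. By Frostman's criterion, this set has dimension at least $u$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ai} M. Aizenman, The intersection of Brownian paths as a case study of a renormalization group method for quantum field theory, \emph{Comm. Math. Phys.} 97 (1985).
\bibitem{BX} J. Bi and F. Xu, A first-order limit law for functionals of two independent fractional Brownian motions in the critical case, \emph{J. Theoret. Probab.} 29 (2016).
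\bibitem{CDP} W.-K. Chen, N. Dafnis and G. Paouris, Improved H\"older and reverse H\"older inequalities for Gaussian random vectors, \emph{Adv. Math.} 280 (2015).
\bibitem{Du} B. Duplantier, Intersections of random walks. A direct renormalization approach, \emph{Comm. Math. Phys.} 117 (1988).
\bibitem{HN} Y. Hu and D. Nualart, Renormalized self-intersection local time for fractional Brownian motion, \emph{Ann. Probab.} 33 (2005).
\bibitem{JN} A. Jaramillo and D. Nualart, Functional limit theorem for the self-intersection local time of the fractional Brownian motion, arXiv:1701.05289.
\bibitem{Ka} J.-P. Kahane, Positive martingales and random measures, \emph{Chinese Ann. Math. Ser. B} 8 (1987).
\bibitem{KL} D. Khoshnevisan and C. Y. Lee, On the slow points of fractional Brownian motion, arXiv:2603.07483.
\bibitem{KM} A. Klenke and P. M\"orters, The multifractal spectrum of Brownian intersection local times, \emph{Ann. Probab.} 33 (2005).
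\bibitem{KR} A. N. Kolmogorov and Yu. A. Rozanov, On strong mixing conditions for stationary Gaussian processes, \emph{Theory Probab. Appl.} 5 (1960).
\bibitem{La91} G. F. Lawler, \emph{Intersections of Random Walks}, Birkh\"auser, 1991.
\bibitem{La92} G. F. Lawler, Escape probabilities for slowly recurrent sets, \emph{Probab. Theory Related Fields} 94 (1992).
\bibitem{La96} G. F. Lawler, Hausdorff dimension of cut points for Brownian motion, \emph{Electron. J. Probab.} 1 (1996).
\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner, Values of Brownian intersection exponents II: Plane exponents, \emph{Acta Math.} 187 (2001).
\bibitem{Le} P. L\'evy, Le mouvement brownien plan, \emph{Amer. J. Math.} 62 (1940).
\bibitem{Mo} G. M. Molchan, Maximum of a fractional Brownian motion: probabilities of small values, \emph{Comm. Math. Phys.} 205 (1999).
\bibitem{Mon} C. M\"onch, Local structure at the maximum and sharp persistence asymptotics of rough fractional Brownian motion, arXiv:2607.21374.
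\bibitem{NS} I. Norros and E. Saksman, Local independence of fractional Brownian motion, \emph{Stochastic Process. Appl.} 119 (2009).
\bibitem{PS} Y. Peres and W. Schlag, Two Erd\H{o}s problems on lacunary sequences: chromatic number and Diophantine approximation, \emph{Bull. Lond. Math. Soc.} 42 (2010).
\bibitem{Ro} J. Rosen, The intersection local time of fractional Brownian motion in the plane, \emph{J. Multivariate Anal.} 23 (1987).
\bibitem{Sl} G. Slade, Critical exponents for long-range $O(n)$ models below the upper critical dimension, \emph{Comm. Math. Phys.} 358 (2018).
\bibitem{Ta} M. Talagrand, Multiple points of trajectories of multiparameter fractional Brownian motion, \emph{Probab. Theory Related Fields} 112 (1998).
\bibitem{WX} D. Wu and Y. Xiao, Regularity of intersection local times of fractional Brownian motions, \emph{J. Theoret. Probab.} 23 (2010).
\end{thebibliography}
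\end{document}
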